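# Genuinely sharp heat kernel bounds on weighted convex polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the Neumann heat kernel of an arbitrary Euclidean or spherical convex polytope carrying an arbitrary integrable product of powers of the distances to its walls. The same estimate holds for polytopes in Riemannian manifolds, away from the cut locus. The known sharp bounds on the interval, ball and simplex are special cases. As consequences we prove the Graczyk–Sawyer conjecture on the invariant Dunkl kernel for all root systems, and obtain sharp heat kernel bounds for Heckman–Opdam polynomials and for simply connected compact symmetric spaces of every rank.

## 1. Introduction

### 1.1. Previous results

Kerkyacharian, Petrushev and Xu [KPX] proved the bounds

$$
\frac{c_1e^{-d(x,y)^2/(c_2t)}}{\sqrt{V(x,\sqrt t)V(y,\sqrt t)}}\le p_t(x,y)\le\frac{c_3e^{-d(x,y)^2/(c_4t)}}{\sqrt{V(x,\sqrt t)V(y,\sqrt t)}}
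$$

for certain weighted Laplacians with polynomial eigenfunctions on convex subsets of manifolds. Their examples are the interval, the ball (viewed as a hemisphere) and the simplex (viewed as a spherical orthant), and they asked for others. The two sides of these bounds differ by an exponentially large factor.

A bound is *genuinely sharp* if its two sides differ by a constant factor. The best results of this kind that I know in this area are the following.

* Nowak, Sjögren and Szarek [NSS1] treated compact symmetric spaces of rank one, and the interval, ball and simplex with exponents $\kappa_i\ge0$ (in the notation below). In [NSS2] they completed the case of the interval.
* Hanrahan [Ha] extended the bounds on the ball and simplex to the full range $\kappa_i>-1/2$. Some conic domains are treated in [HK].
* Graczyk and Sawyer [GrS1, GrS2] conjectured a sharp bound on Weyl chambers with the Dunkl weight, and proved it in type $A_n$. Anker and Trojan [AT] treated the dihedral groups. See [Pl] for a recent account.

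The results on the ball and simplex rely on explicit product formulas. Our method uses no special functions, no symmetry and no knowledge of the spectrum.

### 1.2. Setting

As in [KPX], let $M$ be a complete connected $n$-dimensional Riemannian manifold satisfying volume doubling and the Poincaré inequality, for example $\mathbb R^n$ or any compact manifold. Let $d$ be its distance. Given $\ell_1,\dots,\ell_m\in C^\infty(M)$, $m\ge1$, put

$$\Omega=\{\ell_1>0,\dots,\ell_m>0\},\qquad W_i=\{\ell_i=0\}.$$

We call $\Omega$ a *convex polytope* with *walls* $W_i$ if the following hold.

* **(P1)** $\Omega$ is nonempty and relatively compact, and any two of its points are joined by a minimizing geodesic of $M$ lying in $\Omega$.
* **(P2)** $d\ell_i\neq0$ on $W_i$. If two points of $W_i$ are joined by a unique minimizing geodesic, that geodesic lies in $W_i$.

Affine functions on $\mathbb R^n$ and linear functions on $\mathbb S^n$ satisfy (P2). Any number of walls may meet, at any angles.

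Let $w_0$ be smooth and positive near $\overline\Omega$, let $\kappa_i\in\mathbb R$, and put

$$d\mu=w\,d\mathrm{vol},\qquad w=w_0\prod_{i=1}^m\ell_i^{2\kappa_i}.$$

**The only condition on the exponents is $\mu(\Omega)<\infty$.** Let $-L$ be the self-adjoint operator of the form $\int_\Omega|\nabla f|^2d\mu$ on

$$H^1=\{f\in W^{1,2}_{\rm loc}(\Omega):\ f,|\nabla f|\in L^2(\mu)\}.$$

Let $p_t(x,y)$ be the kernel of $e^{tL}$ with respect to $\mu$. For $t\ge1$ one has $p_t\asymp1$, by (2.4) below.

### 1.3. New results

**Theorem A.** *Let $K\subset\overline\Omega\times\overline\Omega$ be compact and contain no pair $(x,y)$ with $x$ in the cut locus of $y$. Then, uniformly in $(x,y)\in K$ and $0<t\le1$,*

$$
p_t(x,y)\asymp t^{-n/2}\,e^{-d(x,y)^2/4t}\prod_{i=1}^m\big(t+\ell_i(x)\ell_i(y)\big)^{-\kappa_i}.\tag{1.1}
$$

*In particular, for a Euclidean polytope this holds for all $x,y\in\overline\Omega$.*

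On the sphere we also cover the cut locus.

**Theorem B.** *Let $M=\mathbb S^n$ and $\ell_i(z)=a_i\cdot z$, with unit vectors $a_i\in\mathbb R^{n+1}$. Put $\omega=t+\pi-d(x,y)$. Then, uniformly in all $x,y\in\overline\Omega$ and $0<t\le1$,*

$$
p_t(x,y)\asymp t^{-n/2}\,\omega^{-(n-1)/2}\,e^{-d(x,y)^2/4t}\prod_{i=1}^m\big(t\omega+\ell_i(x)\ell_i(y)\big)^{-\kappa_i}.\tag{1.2}
$$

The ball is the case $m=1$, $w_0=1$. The simplex is, after rescaling time by 4, the case where $w_0=1$ and the $a_i$ form an orthonormal basis. These two cases are the theorems of [Ha]. Theorem B also allows arbitrary smooth positive factors in these weights. It further covers the invariant orthogonal polynomials on the sphere and ball attached to any finite reflection group [DX].

**Theorem C.** *Let $\ell_i(z)=a_i\cdot z$ define a nonempty cone $\mathcal C=\{\ell_i>0\ \forall i\}\subset\mathbb R^n$, and let $\prod\ell_i^{2\kappa_i}dz$ be finite on its bounded subsets. Then the Neumann semigroup of $\mathcal C$ has a kernel satisfying (1.1), uniformly in $x,y\in\mathcal C$ and $t>0$.*

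**Corollary D (the Graczyk–Sawyer conjecture).** *For every root system $\mathcal R$, crystallographic or not, and every multiplicity $k\ge0$, the invariant Dunkl kernel satisfies, for all $x,y$ in the closed positive chamber,*

$$\mathcal J_k(x,y)\asymp e^{x\cdot y}\prod_{\alpha\in\mathcal R_+}\big(1+\alpha(x)\alpha(y)\big)^{-k_\alpha}.$$

**Corollary E.** *(a) Let $\mathcal R$ be a crystallographic root system spanning $\mathbb R^n$, possibly non-reduced. Let $k$ be a real multiplicity for which $\prod_{\mathcal R_+}\sin^{2k_\alpha}\alpha(x)$ is integrable on the alcove $\{0<\alpha<\pi\ \forall\alpha\in\mathcal R_+\}$. On the closed alcove, for $0<t\le1$, the heat kernel of the Heckman–Opdam polynomials is comparable to*

$$
t^{-n/2}e^{-|x-y|^2/4t}\prod_{\alpha\in\mathcal R_+}\Big[\big(t+\alpha(x)\alpha(y)\big)\big(t+(\pi-\alpha(x))(\pi-\alpha(y))\big)\Big]^{-k_\alpha}.
$$

*(b) Let $\mathbb X$ be a simply connected compact symmetric space, with restricted roots $\mathcal R$ of multiplicities $m_\alpha$. For $H$ in the closed alcove and $0<t\le1$, its heat kernel satisfies*

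$$
p^{\mathbb X}_t(o,\operatorname{Exp}_oH)\asymp t^{-\dim\mathbb X/2}\,e^{-|H|^2/4t}\prod_{\alpha\in\mathcal R_+}\big(t+\pi-\alpha(H)\big)^{-m_\alpha/2}.
$$

Compared with the abstract theorem of [KPX], we drop all assumptions on eigenfunctions, but we require a polytope and a power weight. All the examples in [KPX] have this form.

**Method.** We follow $p_s(y,\cdot)$ along the geodesic from $y$ to $x$, through a Gaussian window of width $\sqrt s$. Outside a set of times of bounded logarithmic measure, each wall is either much closer to the centre of the window than $\sqrt s$, or much farther. We bound a weighted $L^2$ norm from above, following Davies [Da]. We bound a logarithmic mean from below, following Nash's idea as presented in [FS]. The main point is that the two differential inequalities have the same leading term and integrable errors. Splitting the kernel at time $t/2$ to handle the cut locus goes back to Molchanov [Mo].

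**Conventions.** Constants may depend on $M,\ell_i,\kappa_i,w_0,K$, but never on $x,y,s,t$. In a chart, the dot product and $\partial$ are Euclidean, while $\nabla$ and $\langle\cdot,\cdot\rangle$ are Riemannian. We write $d_y=d(y,\cdot)$, $B(y,r)=\{z\in\Omega:d_y(z)<r\}$ and $V(y,r)=\mu(B(y,r))$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$.

## 2. Preliminaries

### 2.1. Charts and volumes

By (P2), in normal coordinates at a point of $W_i$, the hypersurface $W_i$ is locally star-shaped about the origin. Being smooth, it coincides near the origin with its tangent hyperplane. Thus the walls are totally geodesic.

For $q\in\overline\Omega$ let $I_q=\{i:q\in W_i\}$. In a small normal coordinate ball at $q$, of radius at most 1, we therefore have

$$
\ell_i=e^{\theta_i}\,a_i\cdot z\ \ (i\in I_q),\qquad \ell_i=e^{\theta_i}\ \ (i\notin I_q),\qquad d\mu=e^{\theta}\prod_{i\in I_q}(a_i\cdot z)^{2\kappa_i}dz.\tag{2.1}
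$$

Here $|a_i|=1$, and $\theta_i,\theta$ are smooth on the closed ball. In this chart $\Omega$ is the convex cone $\{a_i\cdot z>0,\ i\in I_q\}$. We may assume that $d$ is within a factor 2 of the Euclidean distance.

Fix finitely many such charts covering $\overline\Omega$. Fix $\delta>0$ such that every ball of $M$ with radius $4\delta$ and centre in $\overline\Omega$ lies in one of them.

Let $P_I$ be the orthogonal projection onto $\bigcap_{i\in I}a_i^\perp$. By equivalence of norms on the span of $\{a_i\}_{i\in I}$, there is $C_0\ge1$ with

$$|v-P_Iv|\le C_0\max_{i\in I}|a_i\cdot v|.\tag{2.2}$$

**Lemma 1.** *For $x\in\overline\Omega$ and $0<r\le1$, we have $V(x,r)\asymp r^n\prod_i(r+\ell_i(x))^{2\kappa_i}$.*

*Proof.* By (2.1) it suffices to treat Euclidean balls in a cone $\mathcal C=\{a_i\cdot z>0\}$ with measure $\prod(a_i\cdot z)^{2\kappa_i}dz$. By homogeneity this measure is finite on bounded sets, and we may take $r=1$.

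Fix a closed ball $B_0\subset\mathcal C\cap\{|z|<1\}$. On $x+B_0$ we have $a_i\cdot z\asymp1+a_i\cdot x$. This gives the lower bound.

For the upper bound, choose $R=(2C_0)^j$, $0\le j\le m$, such that no $a_i\cdot x$ lies in $(R,2C_0R]$. Put $I=\{i:a_i\cdot x\le R\}$ and $x'=P_Ix$. Then $|x-x'|\le C_0R$, so $a_i\cdot x'>0$ for $i\notin I$. Near $x'$, the cone $\mathcal C$ therefore coincides with $\mathcal C_I=\{a_i\cdot z>0,\ i\in I\}$, and $\prod_{i\in I}(a_i\cdot z)^{2\kappa_i}$ is integrable there.

By translation and homogeneity, the integral of this product over $\mathcal C_I\cap\{|z-x'|<C_0R+1\}$ is finite and depends only on $(I,R)$. There are finitely many such pairs. For $i\notin I$ we have $a_i\cdot z\asymp1+a_i\cdot x$ when $|z-x|<1$. For $i\in I$ we have $1+a_i\cdot x\asymp1$. The upper bound follows. ∎

### 2.2. Rough bounds

By [KPX, Theorem 2.11], $\Omega$ is an inner uniform domain, with inner distance $d$. By Lemma 1, $\mu$ is doubling. Since $\ell_i$ is Lipschitz and $\ell_i\gtrsim\min(1,d(\cdot,W_i))$ on $\Omega$, we have $w\asymp w(x)$ on $B(x,r)$ whenever $Cr\le d(x,\partial\Omega)$.

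These are the hypotheses of the theorem of Gyrya and Saloff-Coste [GyS, Theorem 3.34], restated as [KPX, Theorem 2.8]. It gives the Poincaré inequality

$$\int_B|f-f_B|^2d\mu\lesssim r^2\int_B|\nabla f|^2d\mu,\qquad B=B(x,r),\tag{2.3}$$

where $f_B$ is the $\mu$-mean on $B$. It also gives a heat kernel that is continuous on $\overline\Omega\times\overline\Omega$ and has two-sided Gaussian bounds. Under doubling, the upper bound self-improves to any exponent below the optimal one [CS, §4]. Thus, for every $\eta\in(0,1)$,

$$
\frac{c\,e^{-Cd(y,z)^2/s}}{V(y,\sqrt s)}\le p_s(y,z)\le\frac{C_\eta\,e^{-(1-\eta)d(y,z)^2/4s}}{V(y,\sqrt s)},\qquad s>0.\tag{2.4}
$$

Note also that $s^C\lesssim V(y,\sqrt s)\lesssim1$ for $s\le1$.

### 2.3. Integration by parts

Call a smooth vector field $X$ on $\overline\Omega$ *tangential* if each $X\ell_i/\ell_i$ is bounded on $\Omega$. Then $\operatorname{div}_\mu X=\operatorname{div}X+X\log w$ is bounded.

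**Lemma 2.** *If $X$ is tangential, $f\in W^{1,1}_{\rm loc}(\Omega)$ and $f,|\nabla f|\in L^1(\mu)$, then $\int Xf\,d\mu=-\int f\operatorname{div}_\mu X\,d\mu$.*

*Proof.* The functions $\zeta_j=\prod_i\chi(j^{-1}\log(1/\ell_i))$ have compact support in $\Omega$, tend to 1, and satisfy $|X\zeta_j|\le C_X/j$. Apply the divergence theorem to $f\zeta_jX$ and let $j\to\infty$. ∎

### 2.4. Geodesics

The set of pairs not in each other's cut locus is open and symmetric. Replace $K$ by a symmetric compact neighbourhood in $\overline\Omega\times\overline\Omega$ inside this set. By continuity of $p_t$, it then suffices to prove (1.1) for $(x,y)\in K$ with $x,y\in\Omega$.

Let $g:[0,1]\to\Omega$ be the minimizing geodesic from $y$ to $x$. It depends smoothly on $(x,y)$ near $K$. Put $D=d(x,y)$ and

$$Q=(1-\tau)d_y^2+\tau d_x^2-\tau(1-\tau)D^2.$$

**Lemma 3.** *Let $0\le\tau\le1/2$ and $\gamma=g(\tau)$. After decreasing $\delta$, the following hold uniformly.*

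*(a) $\ell_i(\gamma)\asymp\ell_i(y)+\tau\ell_i(x)$, and $|(\ell_i\circ g)'(\tau)|\lesssim\ell_i(x)+\ell_i(y)$.*

*(b) On $\Omega$ we have $Q\asymp d_\gamma^2$, and $|\nabla Q|\lesssim d_\gamma$ almost everywhere.*

*(c) On $\{d_\gamma<4\delta\}$, the functions $d_x^2,d_y^2$ have bounded $C^3$ norms. In a chart containing this ball,*

$$
(z-\gamma)\cdot\partial Q(z)\gtrsim|z-\gamma|^2,\qquad \tfrac12\nabla Q(z)=z-\gamma+O\big(\tau|z-\gamma|+|z-\gamma|^2\big).
$$

*Proof.* (a) Put $f=\ell_i\circ g>0$ and $\lambda=f(0)+f(1)$. We first claim that $f+|f'|\lesssim\lambda$ on $[0,1]$. This is trivial unless $\lambda$ is small. In that case there are $x',y'\in W_i$ within distance $C\lambda$ of $x,y$. By (P2), $\ell_i$ vanishes on the geodesic joining them, and smooth dependence on the endpoints proves the claim.

The function $v\mapsto\operatorname{Hess}\ell_i(v,v)$ on $TM$ vanishes on the regular level set $\{\ell_i=0,\ d\ell_i(v)=0\}$, because $W_i$ is totally geodesic. Hence $|f''|\lesssim f+|f'|$. By Gronwall's lemma, all values of $f+|f'|$ on $[0,1]$ are comparable. So $f+|f'|\asymp\lambda$ and $|f''|\lesssim\lambda$.

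For $0\le h\le\tau$, Taylor's formula and $f(\tau\pm h)\ge0$ give $h|f'(\tau)|\le f(\tau)+C\lambda h^2$. Therefore $ch\lambda\le2f(\tau)+C\lambda h^2$. Taking $h$ to be a small multiple of $\tau$ gives $f(\tau)\gtrsim\tau\lambda$. Together with $|f(\tau)-f(0)|\lesssim\tau\lambda$, this proves (a).

(b), (c) We have

$$Q=\big((1-\tau)d_y-\tau d_x\big)^2+\tau(1-\tau)\big((d_x+d_y)^2-D^2\big).$$

So $Q\ge0$, with equality only at $\gamma$. Near $z=\gamma$, the functions $d_x^2(z)$ and $d_y^2(z)$ are jointly smooth in all variables.

If $\tau=0$ or $x=y$, then $\frac12\operatorname{Hess}Q$ at $\gamma$ is the metric. Otherwise, by the second variation formula, $\frac12\operatorname{Hess}Q(v,v)$ is $\tau(1-\tau)$ times the index form of the broken Jacobi field with values $0,v,0$ at $0,\tau,1$. This is positive for $v\neq0$, since $g$ has no point conjugate to $y$.

By compactness of $K\times[0,\frac12]$, the Hessian is uniformly positive definite. As an endomorphism it equals $2\,\mathrm{Id}+O(\tau)$. Taylor's formula now gives (c), and also (b) near $\gamma$. Away from $\gamma$, (b) follows from compactness and the Lipschitz continuity of $Q$. ∎

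## 3. Proof of Theorem A

### 3.1. The moving window

Fix $x,y$ as above and $0<t\le1$. For $s_0:=t^2/2\le s\le t/2$, put $\tau=s/t$, $\gamma=\gamma_s=g(\tau)$, and

$$
A=\frac{d_y^2}{4s},\qquad\tilde A=\frac{d_x^2}{4(t-s)},\qquad\Phi=A+\tilde A-\frac{D^2}{4t}=\frac{Q}{4s(1-\tau)},\qquad U=\frac{\nabla(d_y^2-d_x^2)}{2t}.
$$

Almost everywhere,

$$\partial_sA=-|\nabla A|^2,\qquad\partial_s\tilde A=|\nabla\tilde A|^2,\tag{3.1}$$

$$\nabla A=(1-\tau)\nabla\Phi+\tfrac12U,\qquad\nabla\tilde A=\tau\nabla\Phi-\tfrac12U.\tag{3.2}$$

Also $U(\gamma_s)=\dot\gamma_s$. Put $\rho=d_\gamma/\sqrt s$ and $\mathcal N=B(\gamma,\delta)$. By Lemma 3,

$$\Phi\asymp\rho^2\ \text{ and }\ \sqrt s\,|\nabla\Phi|\lesssim\rho\ \text{ on }\Omega,\qquad\sqrt s\,|\nabla\Phi|\asymp\rho\ \text{ on }\mathcal N.\tag{3.3}$$

Define $Z=\int e^{-\Phi}d\mu$ and $d\nu=Z^{-1}e^{-\Phi}d\mu$. We write $\|\cdot\|$ for the norm of $L^2(\nu)$. Doubling gives

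$$Z\asymp V(\gamma,\sqrt s),\qquad\int\rho^j\,d\nu\le C_j\quad(j\ge0).\tag{3.4}$$

Let $b_i=\ell_i(\gamma_s)/\sqrt s$, and set

$$
N=n+2\sum_{b_i\le1}\kappa_i,\qquad J=2\sum_{b_i>1}\kappa_i\frac d{ds}\log\ell_i(\gamma_s),\qquad\varepsilon=\tau^{1/4}+\sum_i\min(b_i,b_i^{-1}).
$$

Since $s\le\tau$, we have $\sqrt s\le\varepsilon^2$ and $\tau\le\varepsilon\le m+1$. Lemma 3(a) gives

$$\Big|\frac d{ds}\log\ell_i(\gamma_s)\Big|\lesssim\frac1s,\qquad b_i\asymp\frac{\ell_i(y)}{\sqrt s}+\frac{\ell_i(x)\sqrt s}t.\tag{3.5}$$

Each of the last two summands has the form $b(s)=as^{\pm1/2}$, and for such a function $\int_0^\infty\min(b,b^{-1})\,ds/s=4$. As $b_i$ is comparable to the larger summand,

$$\int_{s_0}^{t/2}\varepsilon\,\frac{ds}s\lesssim1.\tag{3.6}$$

### 3.2. Two tangential fields

The key step is to approximate $\nabla\Phi$ and $U$ by tangential fields of almost constant divergence. The construction is made for each fixed $s$ and is never differentiated in $s$.

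**Lemma 4.** *There are tangential fields $X,T$ and a function $0\le\chi_0\le1$, all vanishing on $\Omega\setminus\mathcal N$, such that almost everywhere on $\Omega$*

$$|X-2s\chi_0\nabla\Phi|\lesssim\varepsilon\sqrt s\,(1+\rho),\qquad(1-\chi_0)+|\operatorname{div}_\mu X-N|\lesssim\varepsilon(1+\rho),\tag{3.7}$$

$$\sqrt s\,|T-U|+s\,|\operatorname{div}_\mu T-J|\lesssim\varepsilon(1+\rho)^2.\tag{3.8}$$

*Proof.* Work in a chart (2.1) containing the $4\delta$-ball about $\gamma$. Let $\varepsilon_0,c_0>0$ be small constants.

*Construction of $X$.* If $\varepsilon\ge\varepsilon_0$, take $X=0$ and $\chi_0=0$. Otherwise let $I=\{i:b_i\le1\}$. For $i\in I$ we have $\ell_i(\gamma)\le\varepsilon\sqrt s$. Thus $I\subset I_q$, and $|\gamma-P_I\gamma|\lesssim\varepsilon\sqrt s$ by (2.2). For $i\notin I$ we have $\ell_i(\gamma)\ge\sqrt s/\varepsilon$. Put

$$\chi_0(z)=\chi\Big(\frac{\varepsilon|z-\gamma|}{c_0\sqrt s}\Big),\qquad X(z)=\chi_0(z)\,(z-P_I\gamma).$$

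On the support of $\chi_0$ we have $|z-\gamma|\le2c_0\sqrt s/\varepsilon\le2c_0\varepsilon$. For small $c_0$, this support lies in $\{d_\gamma<\delta\}$, and on it $a_i\cdot z\gtrsim\sqrt s/\varepsilon$ for $i\in I_q\setminus I$. For $i\in I$ we have $a_i\cdot X=\chi_0\,a_i\cdot z$. Hence $X$ is tangential.

On the same support, Lemma 3(c) gives $2s\nabla\Phi=z-\gamma+O(\varepsilon|z-\gamma|)$. This proves the first estimate in (3.7). Next, $1-\chi_0\lesssim\varepsilon\rho$, and

$$
\operatorname{div}_\mu X=\chi_0N+(z-P_I\gamma)\cdot\Big[\partial\chi_0+\chi_0\,\partial\theta+\chi_0\sum_{i\in I_q\setminus I}\frac{2\kappa_ia_i}{a_i\cdot z}\Big].
$$

The bracket is $O(\varepsilon/\sqrt s)$, and $|z-P_I\gamma|\lesssim\sqrt s(1+\rho)$. This proves the second estimate.

*Construction of $T$.* Here $\varepsilon$ need not be small. Number $I_q=\{1,\dots,k\}$ so that the numbers $\beta_i=a_i\cdot\gamma$ are nondecreasing, and put $\beta_{k+1}=1$. Let $v=\dot\gamma_s$, so that $|v|\lesssim1/t$. By (2.1) and (3.5),

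$$\frac{a_i\cdot v}{\beta_i}=\frac d{ds}\log\ell_i(\gamma_s)+O(1/t)=O(1/s)\qquad(i\le k).\tag{3.9}$$

Let $P_j=P_{\{1,\dots,j\}}$, $P_0=\mathrm{Id}$ and $P_{k+1}=0$. Put $v_j=P_{j-1}v-P_jv$ for $1\le j\le k+1$. By (2.2) and (3.9),

$$v=\sum_jv_j,\qquad a_i\cdot v_j=0\ \ (i<j),\qquad|v_j|\lesssim\min(\beta_j/s,\,1/t).$$

Call $j$ *large* if $\beta_j>\sqrt s$, and *small* otherwise. By the definition of $\varepsilon$, we have $\beta_j\gtrsim\sqrt s/\varepsilon$ for large $j$, and $\beta_j\lesssim\varepsilon\sqrt s$ for small $j$. Define

$$\xi_j=\frac{|z-\gamma|}{\beta_j},\qquad\chi_j=\chi(\xi_j/c_0),\qquad T=\sum_{j\text{ large}}\chi_jv_j.$$

For small $c_0$, the support of $\chi_j$ lies in $\{d_\gamma<\delta\}$, and on it $a_i\cdot z\ge\beta_i/2$ for $j\le i\le k$. Since $a_i\cdot v_j=0$ for $i<j$, the field $T$ is tangential.

We check (3.8) on $\mathcal N$. For large $j$,

$$\xi_j\lesssim\sqrt s\,\rho/\beta_j\lesssim\varepsilon\rho,\qquad1-\chi_j\lesssim\min(\xi_j,\xi_j^2),\qquad\beta_j|\partial\chi_j|\lesssim\xi_j.$$

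Hence

$$\sqrt s\,|T-v|\lesssim\sum_{j\text{ small}}\frac{\beta_j}{\sqrt s}+\sum_{j\text{ large}}\frac{\beta_j}{\sqrt s}\,\xi_j^2\lesssim\varepsilon(1+\rho^2).$$

By Lemma 3(c), $\sqrt s\,|U-v|\lesssim\sqrt s\,|z-\gamma|/t\lesssim\tau\rho$. This bounds the first term of (3.8).

For large $j$,

$$
\begin{aligned}
\operatorname{div}_\mu(\chi_jv_j)&=v_j\cdot\partial\chi_j+\chi_j\,v_j\cdot\partial\theta+\chi_j\sum_{i=j}^k2\kappa_i\frac{a_i\cdot v_j}{a_i\cdot z}\\
&=\sum_{i=j}^k2\kappa_i\frac{a_i\cdot v_j}{\beta_i}+O\Big(\frac{\xi_j}s+\frac1t\Big).
\end{aligned}
$$

If $i$ is large and $j$ is small, then $|v_j|/\beta_i\lesssim\varepsilon/s$. Summing over large $j$ therefore gives

$$\operatorname{div}_\mu T=\sum_{i\le k,\ i\text{ large}}2\kappa_i\frac{a_i\cdot v}{\beta_i}+O\Big(\frac{\varepsilon(1+\rho)}s\Big).$$

By (3.9), this sum is $J+O(\varepsilon/s)$. Indeed, indices outside $I_q$ contribute $O(1/t)$ to $J$. If the conditions "$i$ is large" and "$b_i>1$" disagree for some $i\le k$, then $b_i\asymp1$, so $\varepsilon\asymp1$ and that term is $O(\varepsilon/s)$.

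Outside $\mathcal N$ we have $T=0$ and $\rho\ge\delta/\sqrt s$. So there $\varepsilon\rho\gtrsim1$, $\sqrt s|U|\lesssim\rho$ and $s|J|\lesssim1$, and (3.8) holds as well. ∎

### 3.3. A Poincaré inequality for the window

**Lemma 5.** *For bounded $h\in H^1$,*

$$\Big\|h-\int h\,d\nu\Big\|^2\lesssim s\|\nabla h\|^2+s^2\|h\|_\infty^2.$$

*Proof.* Let $\Lambda\ge1$ be a constant to be chosen. Subtract from $h$ its $\mu$-mean on the ball $\{\rho<10\Lambda\}$. This at most doubles $\|h\|_\infty$, and it suffices to bound $\|h\|^2$. By (2.3), and by (3.4) with $j=4$,

$$\int_{\rho<10\Lambda}h^2d\nu\le C_\Lambda s\|\nabla h\|^2,\qquad\int_{\Omega\setminus\mathcal N}h^2d\nu\lesssim s^2\|h\|_\infty^2.\tag{3.10}$$

Now let $z\in\mathcal N$ with $\rho(z)\ge10\Lambda$, and put $r=\sqrt s/\rho(z)$. Let $z'\in\Omega$ be the point of the coordinate segment $[z,\gamma]$ with $|z-z'|=\Lambda r$. Lemma 3(c) gives $\Phi(z')\le\Phi(z)-c\Lambda$.

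The balls $B=B(z,r)$ and $B'=B(z',r)$ lie in $B^*=B(z,3\Lambda r)$, and $|\rho-\rho(z)|\le1$ on $B^*$. By (3.3), the oscillation of $\Phi$ is at most $C$ on each of $B,B'$, and at most $C\Lambda$ on $B^*$.

By doubling, $\mu(B)\le C\Lambda^C\mu(B')$. Comparing $h$ with $h_{B^*}$ on $B$ and on $B'$, and using (2.3), we get

$$\int_Bh^2d\mu\le C\Lambda^C\int_{B'}h^2d\mu+C_\Lambda s\int_{B^*}|\nabla h|^2d\mu.$$

Consequently

$$\int_Bh^2d\nu\le C\Lambda^Ce^{-c\Lambda}\int_{B^*}h^2d\nu+C_\Lambda s\int_{B^*}|\nabla h|^2d\nu.$$

By Vitali's lemma, $\mathcal N\cap\{\rho\ge10\Lambda\}$ is covered by such balls $B$ for which the balls $B(z,r/5)$ are disjoint. Intersecting balls $B^*$ have radii within a factor 2. So, by doubling, their overlap is at most $C\Lambda^C$. Summing, and fixing $\Lambda$ large, we obtain

$$\int_{\mathcal N\cap\{\rho\ge10\Lambda\}}h^2d\nu\le\tfrac12\|h\|^2+Cs\|\nabla h\|^2.$$

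Add (3.10) and absorb the term $\frac12\|h\|^2$. ∎

### 3.4. Matching upper and lower estimates

Put $u=p_s(y,\cdot)$ and $F=ue^A$, and define

$$E(s)=Z\int F^2d\nu,\qquad G(s)=\int\log F\,d\nu,\qquad\Theta=\frac1{V(y,t)}\exp\Big(-\int_{s_0}^{t/2}\frac N{2s}\,ds\Big).$$

**Proposition 6.** *At $s=t/2$ we have $E\lesssim\Theta$ and $Ze^{2G}\gtrsim\Theta$.*

*Proof.* The curve $s\mapsto u$ is smooth with values in the domain of $L$. By (2.4), $u$ lies between positive constants on $[s_0,t/2]$. The functions $A,\tilde A$ are Lipschitz in space and smooth in $s$. So $E$ and $G$ may be differentiated, and the test functions used below belong to $H^1$.

*Initial values.* At $s=s_0$ we have $d(y,\gamma)=Dt/2\lesssim\sqrt{s_0}$. Hence $A\lesssim1+\rho^2$ and $Z\asymp V(y,t)$. From (2.4) with small $\eta$, (3.3), (3.4) and doubling,

$$E(s_0)\lesssim V(y,t)^{-1},\qquad Z(s_0)e^{2G(s_0)}\gtrsim V(y,t)^{-1}.\tag{3.11}$$

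*Upper estimate.* Let $\psi=A-\Phi/2$ and $f=ue^\psi$, so that $E=\int f^2d\mu$. By (3.1), $\partial_s\psi+|\nabla\psi|^2=-\frac14|\nabla\Phi|^2$. Testing the heat equation with $ue^{2\psi}$ gives

$$-\tfrac12E'=\int\Big(|\nabla f|^2+\tfrac14|\nabla\Phi|^2f^2\Big)d\mu.$$

Let $0<\sigma\le1$. Expand $\int|\nabla f+\frac\sigma{4s}fX|^2d\mu\ge0$ and apply Lemma 2 to $f^2$. This yields

$$-\frac s2E'\ge\int\mathcal P f^2d\mu,\qquad\mathcal P=a^2-\frac{\sigma^2|X|^2}{16s}+\frac\sigma4\operatorname{div}_\mu X,\qquad a=\frac{\sqrt s}2|\nabla\Phi|.$$

Outside $\mathcal N$ we have $\mathcal P\ge0$. On $\mathcal N$ we have $a\asymp\rho$, so (3.7) gives

$$\mathcal P\ge(1-\sigma^2)a^2+\frac{\sigma N}4-C_1\sigma\varepsilon(1+a^2),$$

with $C_1$ independent of $\sigma$. Choose $\sigma=(1+C_1\varepsilon)^{-1}$. Then $C_1\sigma\varepsilon=1-\sigma\le1-\sigma^2$, and hence $\mathcal P\ge(N-C\varepsilon)/4$ on $\mathcal N$.

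Outside $\mathcal N$ we have $\Phi\ge c/s$ and $A\le C/s$. So (2.4) with small $\eta$ gives $f^2\lesssim s^{-C}e^{2\eta A-\Phi}\lesssim e^{-c'/s}$ there. Altogether,

$$E'\le-\frac{N-C\varepsilon}{2s}E+Ce^{-c/s}.$$

The integrating factor on $[s_0,t/2]$ is at most $t^{-C}$. By (3.6), (3.11) and $V(y,t)\lesssim1$,

$$E(t/2)\lesssim\exp\Big(-\int_{s_0}^{t/2}\frac N{2s}ds\Big)\big(E(s_0)+t^{-C}e^{-c/t}\big)\lesssim\Theta.$$

*Lower estimate.* For a bounded vector field $Y$ and $\varphi\in H^1$, put

$$S_Y(\varphi)=\int\langle Y,\nabla\varphi-\varphi\nabla\Phi\rangle\,d\nu,\qquad\|\varphi\|_*=\|\varphi\|+\sqrt s\,\|\nabla\varphi\|.$$

By (3.3), $|S_Y(\varphi)|\lesssim s^{-1/2}\|(1+\rho)Y\|\,\|\varphi\|_*$. If $Y$ is tangential, Lemma 2 gives $S_Y(\varphi)=-\int\varphi\operatorname{div}_\mu Y\,d\nu$.

By Lemma 4, both $\nabla\Phi-X/2s$ and $U-T$ are $O(\varepsilon s^{-1/2}(1+\rho)^2)$. With the divergence estimates of that lemma and (3.4), this gives

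$$\Big|S_{\nabla\Phi}(\varphi)+\frac N{2s}\int\varphi\,d\nu\Big|+\Big|S_U(\varphi)+J\int\varphi\,d\nu\Big|\lesssim\frac\varepsilon s\|\varphi\|_*.\tag{3.12}$$

Let $h=\log F$. Testing the heat equation with $e^{-\Phi}/u$ gives

$$\int\frac{\partial_su}u\,d\nu=\int\langle\nabla\log u,\nabla\log u+\nabla\Phi\rangle\,d\nu=\int\langle\nabla h-\nabla A,\nabla h+\nabla\tilde A\rangle\,d\nu.$$

Put $Y=\nabla\tilde A-\nabla A$. By (3.1) and (3.2), $\partial_s\Phi=\langle Y,\nabla\Phi\rangle$ and $Y=(2\tau-1)\nabla\Phi-U$. Therefore

$$G'=\int\partial_sh\,d\nu-\int(h-G)\,\partial_s\Phi\,d\nu=\|\nabla h\|^2+S_Y(h-G)+S_{\nabla A}(1).$$

By (2.4), $\|h\|_\infty\lesssim1/s$. So Lemma 5 gives $\|h-G\|_*\lesssim1+\sqrt s\|\nabla h\|$. Since $h-G$ has $\nu$-mean zero, (3.12) and (3.2) give

$$|S_Y(h-G)|\lesssim\frac\varepsilon s+\frac\varepsilon{\sqrt s}\|\nabla h\|,\qquad S_{\nabla A}(1)=-\frac N{2s}-\frac J2+O\Big(\frac\varepsilon s\Big).$$

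Completing the square in $\|\nabla h\|$, we get

$$G'\ge-\frac N{2s}-\frac J2-\frac{C\varepsilon}s.$$

Finally let $\mathcal V(s)=s^{n/2}\prod_i\max(\sqrt s,\ell_i(\gamma_s))^{2\kappa_i}$. By Lemma 1 and (3.4), $\mathcal V\asymp Z$. The function $\log\mathcal V$ is Lipschitz on $[s_0,t/2]$, with derivative $N/2s+J$ almost everywhere. Hence

$$(2G+\log\mathcal V)'\ge-\frac N{2s}-\frac{C\varepsilon}s.$$

Integrating, and using (3.6) and (3.11), gives $Ze^{2G}\gtrsim\Theta$ at $s=t/2$. ∎

### 3.5. Conclusion

Let $\tilde F,\tilde E,\tilde G,\tilde\Theta$ be the same objects with $x$ and $y$ interchanged. At $s=t/2$ this interchange does not affect $\Phi$, $Z$ or $\nu$. The semigroup law reads

$$p_t(x,y)=e^{-D^2/4t}\,Z\int F\tilde F\,d\nu.$$

By the Jensen and Cauchy–Schwarz inequalities,

$$Ze^{G+\tilde G}\le Z\int F\tilde F\,d\nu\le(E\tilde E)^{1/2}.$$

Proposition 6 therefore gives

$$p_t(x,y)\asymp e^{-D^2/4t}\,(\Theta\tilde\Theta)^{1/2}.\tag{3.13}$$

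It remains to compute $\Theta$. Write $x_i=\ell_i(x)$ and $y_i=\ell_i(y)$. Let $T_i$ be the $ds/s$ measure of $\{s\in[s_0,t/2]:b_i\le1\}$. By Lemma 1,

$$\Theta\asymp t^{-n/2}\prod_i\big[(t^2+y_i^2)e^{T_i}\big]^{-\kappa_i}.$$

By (3.5), $T_i$ differs by $O(1)$ from the $ds/s$ measure of the possibly empty interval $t^2+y_i^2\le s\le t^2/(t+x_i^2)$. Since $x_i$ is bounded,

$$(t^2+y_i^2)e^{T_i}\asymp\max\Big(t^2+y_i^2,\ \frac{t^2}{t+x_i^2}\Big)\asymp y_i^2+\frac{t^2}{t+x_i^2}.$$

Moreover,

$$
\Big(y_i^2+\frac{t^2}{t+x_i^2}\Big)\Big(x_i^2+\frac{t^2}{t+y_i^2}\Big)=x_i^2y_i^2+t^2\Big(1+\frac{x_i^2y_i^2}{(t+x_i^2)(t+y_i^2)}\Big)\asymp(t+x_iy_i)^2.
$$

Substituting in (3.13) proves Theorem A. ∎

## 4. Proof of Theorem B

If $D=d(x,y)$ is bounded away from $\pi$, then $\omega\asymp1$ and Theorem A applies. So let $D=\pi-2\vartheta$, with $\vartheta$ less than a small constant. By continuity we may assume $x,y\in\Omega$, so that $\vartheta>0$. Write

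$$x=\sin\vartheta\;o+\cos\vartheta\;e,\qquad y=\sin\vartheta\;o-\cos\vartheta\;e,$$

where $o\in\Omega$ is the midpoint and $e\perp o$ is a unit vector. With $x_i=\ell_i(x)$ and $y_i=\ell_i(y)$ as before,

$$x_i+y_i=2\sin\vartheta\;\ell_i(o),\qquad|a_i\cdot e|\le\tan\vartheta.\tag{4.1}$$

As in (2.2), there is a unit vector $e'$, orthogonal to all the $a_i$, with $|e-e'|\lesssim\vartheta$. Put

$$\lambda=\sqrt{t/\omega},\qquad L_i=\ell_i(o)+\lambda,\qquad\varrho(z)=1+\frac{|z\cdot e|}{\sqrt t}+\frac{|z-o|}\lambda.$$

Note that $\omega=t+2\vartheta$ and $\sqrt t\lesssim\lambda\le1$. We evaluate $p_t(x,y)=\int p_{t/2}(x,z)p_{t/2}(z,y)\,d\mu(z)$.

**Step 1: the exponent.** Let $S=(d_x+d_y)/2$, $R=(d_y-d_x)/2$ and

$$\Psi=\frac{d_x^2+d_y^2}{2t}-\frac{D^2}{4t}=\frac{R^2+S^2-D^2/4}t.$$

The triangle inequality, applied to $z$ and to $-z$, gives $|S-\pi/2|\le\vartheta$ and $|R|\le\pi/2$. Adding and subtracting $\cos d_x=x\cdot z$ and $\cos d_y=y\cdot z$ gives

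$$\cos S\cos R=\sin\vartheta\;z\cdot o,\qquad\sin S\sin R=\cos\vartheta\;z\cdot e.$$

Thus $|R|\asymp|z\cdot e|$, and

$$0\le S^2-D^2/4\asymp\sin\vartheta-\cos S=\tfrac12\sin\vartheta\,|z-o|^2+O(R^2).$$

It follows that

$$t\Psi\asymp(z\cdot e)^2+\vartheta|z-o|^2,\qquad1+\Psi\asymp\varrho^2.\tag{4.2}$$

Let $\Sigma=\{z\in\Omega:|z\cdot e'|\le1/2\}$. Outside $\Sigma$ we have $\Psi\ge c/t$. By (2.4) with small $\eta$, that region contributes $O(e^{-D^2/4t-c'/t})$, which is dominated by the right side of (1.2).

On $\Sigma$ we have $x\cdot z,\ y\cdot z\ge-3/4$, so Theorem A applies to both factors. The contribution of $\Sigma$ is thus comparable to

$$t^{-n}e^{-D^2/4t}\int_\Sigma e^{-\Psi}\prod_i\big[(t+x_i\ell_i(z))(t+y_i\ell_i(z))\big]^{-\kappa_i}d\mu(z).\tag{4.3}$$

**Step 2: freezing the factors.** For $\alpha\in\{x_i,y_i\}$ we claim

$$\varrho^{-2}\lesssim\frac{t+\alpha\ell_i(z)}{t+\alpha L_i}\le\varrho.\tag{4.4}$$

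The upper bound follows from $|\ell_i(z)-\ell_i(o)|\le\varrho\lambda$. If $\ell_i(o)\ge2\varrho\lambda$, then $\ell_i(z)\ge L_i/3$. Otherwise (4.1) gives $\alpha L_i\lesssim\vartheta\varrho^2\lambda^2\le\varrho^2t$. In both cases the lower bound follows.

**Step 3: the integral.** For each fixed $b>0$ we claim

$$\int_\Sigma e^{-b\varrho^2}d\mu\asymp\sqrt t\,\lambda^{n-1}\prod_iL_i^{2\kappa_i}.\tag{4.5}$$

Write $z\in\Sigma$ as $\cos\phi\;\xi+\sin\phi\;e'$, with $|\phi|\le\pi/6$ and $\xi\in\Omega'=\Omega\cap e'^\perp$. Then $d\mu\asymp d\phi\,d\mu'(\xi)$, where $d\mu'=\prod\ell_i^{2\kappa_i}d\xi$ is a finite measure on the polytope $\Omega'\subset\mathbb S^{n-1}$.

We have $|z\cdot e|\asymp|\phi-\phi_0(\xi)|$, where $\phi_0(\xi)=-\arctan\frac{\xi\cdot e}{e'\cdot e}$ is uniformly Lipschitz and $O(\vartheta)$. The point $o$ has coordinates $(\phi_0(\xi_o),\xi_o)$ for some $\xi_o\in\Omega'$. Since $\lambda\gtrsim\sqrt t$,

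$$\varrho\asymp1+\frac{|\phi-\phi_0(\xi)|}{\sqrt t}+\frac{|\xi-\xi_o|}\lambda.$$

Integration in $\phi$ gives a factor comparable to $\sqrt t$. By doubling, integration in $\xi$ gives a factor comparable to the $\mu'$-measure of the $\lambda$-ball about $\xi_o$. Lemma 1 for $\Omega'$, together with $\ell_i(\xi_o)\asymp\ell_i(o)$, gives (4.5). If $n=1$, then $\Omega'$ is one point and $L_i\asymp1$, so (4.5) holds in that case too.

**Step 4: conclusion.** The powers of $\varrho$ from (4.4) are absorbed by changing the constant in $e^{-b\varrho^2}$. By (4.2) and (4.5), the quantity (4.3) is comparable to

$$t^{-n/2}\omega^{-(n-1)/2}e^{-D^2/4t}\prod_i\big[(x_i+t/L_i)(y_i+t/L_i)\big]^{-\kappa_i}.$$

By (4.1), the $i$-th bracket equals

$$x_iy_i+t\Big(\frac{2\sin\vartheta\;\ell_i(o)}{L_i}+\frac{\omega\lambda^2}{L_i^2}\Big).$$

The sum in parentheses is at most $2\omega$. If $\ell_i(o)\le\lambda$, its second term is at least $\omega/4$. Otherwise its first term is at least $\sin\vartheta$, and its second is $t/L_i^2\ge t/4$. So the sum is comparable to $\omega$, and (1.2) follows. ∎

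## 5. Cones, root systems and symmetric spaces

**Proof of Theorem C.** Apply Theorem A to $\Omega_1=\mathcal C\cap(-1,1)^n$, with exponent 0 on the added walls. Both sides of (1.1) scale in the same way under dilations. So (1.1) holds on $\Omega_R=R\Omega_1$ for $t\le R^2$, with constants independent of $R$.

On $L^2(\mathcal C,\mu)$ consider the closed forms $\int_{\Omega_R}|\nabla f|^2d\mu$, with domains $\{f:f|_{\Omega_R}\in H^1\}$. As $R\to\infty$ they increase to the Neumann form of $\mathcal C$, which is densely defined. By the monotone convergence theorem for forms [Ka, Theorem VIII.3.13a], the semigroups converge strongly.

Let $q_t$ be the right side of (1.1). Passing to the limit gives

$$\langle e^{tL}f_1,f_2\rangle\asymp\iint q_t(x,y)f_1(x)f_2(y)\,d\mu(x)\,d\mu(y)$$

for all nonnegative $f_1,f_2\in L^2(\mu)$ of bounded support. Hence $e^{tL}$ has a kernel comparable to $q_t$. ∎

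**Proof of Corollary D.** We use the following facts from [dJ, Rö], with $d\mu=\prod_{\mathcal R_+}|\alpha(x)|^{2k_\alpha}dx$. The Dunkl Laplacian is essentially self-adjoint in $L^2(\mathbb R^n,\mu)$ on the Schwartz space. On invariant functions it acts as $\operatorname{div}_\mu\nabla$. The kernel of its semigroup on invariant functions is

$$c_k\,t^{-n/2-\sum_{\mathcal R_+}k_\alpha}\,e^{-(|x|^2+|y|^2)/4t}\,\mathcal J_k(x,y/2t),$$

where $\mathcal J_k$ is the average of the Dunkl kernel over the reflection group, a continuous function.

If $f$ is an invariant Schwartz function, then each $\partial_\alpha f/\alpha$ is a Schwartz function. The proof of Lemma 2, with $X=\nabla f$ and a further cutoff at infinity, shows that $f$ lies in the domain of the Neumann operator $L$ of the chamber, with $Lf=\operatorname{div}_\mu\nabla f$. So $L$ agrees with the invariant Dunkl Laplacian on a core of the latter. Both are self-adjoint, so they coincide. Theorem C at $t=1/2$ gives the corollary. ∎

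**Identification of the polynomial kernels.** Let $\Omega$ be a Euclidean or spherical polytope, and let $f$ be smooth and invariant under the reflections in all its walls. Then $\langle\nabla f,\nabla\ell_i\rangle$ vanishes on $W_i$, so $\nabla f$ is tangential. By Lemma 2, $f$ lies in the domain of $L$ and $Lf=\operatorname{div}_\mu\nabla f$.

Consequently, if such functions $f_j$ form an orthonormal basis of $L^2(\mu)$ and $\operatorname{div}_\mu\nabla f_j=-\lambda_jf_j$, then

$$p_t(x,y)=\sum_je^{-\lambda_jt}f_j(x)f_j(y).$$

This applies to the classical polynomials on the ball and simplex, lifted to the sphere as in [KPX]. It also applies to their reflection-invariant analogues [DX] and to the Heckman–Opdam polynomials [RR].

**Proof of Corollary E.** (a) Take the functions $\alpha$ and $\pi-\alpha$, for $\alpha\in\mathcal R_+$, as the $\ell_i$, each with exponent $k_\alpha$. The function $\sin u/(u(\pi-u))$ is smooth and positive near $[0,\pi]$, so the weight has the required form. Apply Theorem A.

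(b) We use the polar decomposition of $\mathbb X$; see [He1, Ch. VII, §8] and [He2, Ch. I, §5 and Ch. II, §3]. The closed alcove parametrizes the orbits of the isotropy group of $o$. The volume measure projects to a multiple of $d\mu=\prod_{\mathcal R_+}\sin^{m_\alpha}\alpha(H)\,dH$, and the radial part of the Laplacian is $\operatorname{div}_\mu\nabla$. The zonal spherical functions give an orthogonal eigenbasis of $L^2(\mu)$, consisting of smooth functions invariant under the affine Weyl group.

By the identification above, $p_t^{\mathbb X}(o,\operatorname{Exp}_oH)$ is a constant multiple of $p_t(H,0)$, with $k_\alpha=m_\alpha/2$. Now apply (a) with $y=0$, and use $\dim\mathbb X=n+\sum_{\mathcal R_+}m_\alpha$. ∎
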